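\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\bP{\mathbb{P}}
\def\bE{\mathbb{E}}
\def\bN{\mathbb{N}}
\def\sR{\mathcal{R}}
\def\sL{\mathcal{L}}
\def\fT{\mathfrak{T}}
\def\ff{\mathsf{f}}
\def\Av{\mathrm{Av}}
\def\Top{\mathrm{Top}}
\def\Rad{\mathrm{Rad}}
\def\eps{\varepsilon}
\def\Lam{\Lambda}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title{\bf Multiple topplings and the geometry of sandpile avalanches in all dimensions above four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We add a grain at the origin to the stationary Abelian sandpile on $\Z^d$, $d\ge5$, and prove that the probability that any site beyond distance $r$ topples twice is smaller than every power of $r$. It follows that the toppling probability equals the Green function up to an error smaller than every power, and that a large avalanche is essentially a single tree of a uniform spanning forest. We deduce exact asymptotics for the tails of the number of topplings, the cluster size and the radius, and we identify the scaling limit of avalanches. The main step compares two successive waves by running the burning algorithm with a clock.
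\end{abstract}

\section{Introduction}

In the Abelian sandpile \cite{BTW,Dhar}, a site of $\Z^d$ holding at least $2d$ grains topples, sending one grain to each neighbour. Athreya and J\'arai \cite{AJ} showed that the stationary laws of the model in finite boxes converge to a measure $\nu$. Sample from $\nu$, add a grain at $0$, and let $n(x)$ be the number of times that $x$ topples. J\'arai and Redig \cite{JR} proved that this avalanche is a.s.\ finite when $d\ge3$. The basic problem is to describe its law, and in particular
\[
\Av=\{x:n(x)\ge1\},\qquad \Top=\sum_x n(x),\qquad \Rad=\max\{|x|:x\in\Av\}.
\]

The main tool is the burning bijection of Majumdar and Dhar \cite{MD}. Ivashkevich, Ktitarev and Priezzhev \cite{IKP} used it to split an avalanche into waves, each corresponding to a tree of a uniform spanning forest. A single wave can therefore be studied through Wilson's algorithm and loop-erased random walk (LERW). The correspondence does not describe the joint law of the waves of one avalanche. Background may be found in \cite{Jar,LP}.

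Priezzhev \cite{Pri} argued that $4$ is the upper critical dimension, and in the physics literature multiple topplings are taken to be negligible above it; see also \cite{KLGP}. For $d\ge5$, J\'arai, Redig and Saada \cite{JRS} proved that $\nu(x\in\Av)\asymp|x|^{2-d}$. Barlow and J\'arai \cite{BJ} estimated lengths and volumes in the forest, and Bhupatiraju, Hanson and J\'arai \cite{BHJ} used their work to find the radius exponent. Hutchcroft \cite{Hut} then proved that $\nu(\Rad>r)\asymp r^{-2}$ and $\nu(\Top>t)\asymp t^{-1/2}$. These results bound an avalanche from below by its last wave and from above by a sum over its waves, so they do not give the constants. The dependence between waves is singled out in \cite{BHJ} as the main difficulty.

The purpose of this paper is to control that dependence for every $d\ge5$. Our main result, Theorem \ref{T:main}, is that for every $A<\infty$,
\[
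\nu\big(n(x)\ge2\text{ for some }|x|\ge r\big)\le C_A\,e^{-(\log r)^A}.
\]
Thus Dhar's formula for the mean of $n(x)$ also gives the toppling probability, to all orders. With $G$ the Green function of simple random walk,
\[
\nu(x\in\Av)=\frac{G(0,x)}{2d}+O(|x|^{-A}).
\]
In Theorems \ref{T:limit} and \ref{T:rad} we deduce that one wave carries almost all of a large avalanche, that the rescaled avalanche converges to the total occupation measure of super-Brownian motion, and that
\[
\nu(\Top>t)\sim\nu(|\Av|>t)\sim\frac1{d\sqrt{2\pi\kappa t}},\qquad
\nu(\Rad>r)\sim\frac{u(0)}{2d^2\kappa\,r^2}.
\]
Here $\kappa$ is the non-intersection probability \eqref{e:kappa}, and $u$ is the positive solution of $\Delta u=u^2$ in the unit ball with infinite boundary values.

Trees of the forest are four-dimensional, so for $d\le8$ one expects two of them to touch on all scales. We therefore do not treat the interaction of waves as a local perturbation. Instead we delay the burning algorithm at certain patterns of heights, which we call gates. At a site common to two successive waves, the second wave is delayed at least as much as the first. A wave leaves a gate behind wherever its branch runs along a long wire with none of the adjacent sites in the tree. To pass a gate, a wave must topple all the adjacent sites. The second pattern is far rarer than the first, and this makes a common site unlikely.

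Burning in an adapted order appears in Chebikin and Pylyavskyy \cite{CP}, and burning in two phases in J\'arai and Werning \cite{JW}. That a wave spreads along a spanning tree of the previous one is used by Bou-Rabee \cite{BR} in two dimensions. Our moment bounds adapt the tree-graph inequalities of \cite{AN,BJ}. A super-Brownian limit for the forest itself was conjectured by van der Hofstad \cite{vdH}. Liu \cite{Liu} proved one by moments for $d=4$, and indicated how to treat $d\ge5$. For percolation, super-Brownian limits and exact one-arm asymptotics were recently obtained in \cite{BH,CCFK}.

\section{Notation}

Throughout, $d\ge5$.

\medskip\noindent{\bf Notation for sets.}
We write $\|x\|$ for the sup norm, $\br x=1+\|x\|$, $Q(x,r)=\{y\in\Z^d:\|y-x\|\le r\}$ and $Q_r=Q(0,r)$. The Euclidean ball about $0$ is $B_r$. The outer vertex boundary of $A$ is $\partial A$, and $\deg_A(v)$ is the number of neighbours of $v$ in $A$.

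\medskip\noindent{\bf Notation for processes.}
$S$ is simple random walk, $\sL$ denotes chronological loop erasure, and $G(x,y)=G(y-x)\asymp\br{x-y}^{2-d}$. For finite $A$ put
\[
\phi_A=G1_A,\qquad \beta(A)=\|G\phi_A\|_\infty\le C\sup_x\sum_{y\in A}\br{x-y}^{4-d}.
\]
Note that $\phi_A\le\beta(A)$. Since $G(x,v)G(v,y)\le CG(x,y)[G(x,v)+G(v,y)]$, for $f\ge0$ we have
\begin{equation}\label{e:3G}
\sum_vG(x,v)f(v)G(v,y)\le C\|Gf\|_\infty\,G(x,y).
\end{equation}
Let $X$ be a Markov chain with Green function at most $CG$, let $\sigma_y$ be its hitting time of $y$, and let $0\le t\le c/\|Gf\|_\infty$. Expanding the exponential and using \eqref{e:3G} gives Khasminskii's bounds
\begin{equation}\label{e:kh}
\bE^xe^{t\sum_sf(X_s)}\le1+Ct\,Gf(x),\qquad
\bE^x\big[e^{t\sum_{s\le\sigma_y}f(X_s)};\sigma_y<\infty\big]\le CG(x,y).
\end{equation}

\medskip\noindent{\bf Notation for forests.}
Let $V$ be a large box centred at $0$, and let $Z\subset H\subset V$. A \emph{forest on $H$ rooted at $Z$} is a spanning tree of the graph obtained from $\Z^d$ by deleting $V\setminus H$ and identifying $Z\cup V^c$ to a point. In such a forest each site is joined to one point of $Z\cup V^c$. We write $T^Z$ for the set joined to $Z$, including $Z$. Let $\ff(H,Z)$ be the number of these forests, and let $g_{H,Z}$ be the inverse of the graph Laplacian with zero boundary values on $Z\cup V^c$. We use the following standard facts; see \cite{LP,FM}.
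\begin{itemize}
\item[(F1)] For $Z'\subset H\setminus Z$, the ratio $\ff(H,Z\cup Z')/\ff(H,Z)$ equals $\det(g_{H,Z}|_{Z'\times Z'})$, and so is at most $\prod_{z\in Z'}g_{H,Z}(z,z)$. Also $g_{H,Z}(v,y)\ff(H,Z)$ counts the forests rooted at $Z\cup\{v\}$ in which $y$ is joined to $v$.
\item[(F2)] The edges of a uniform forest are negatively associated, and adding roots makes the forest stochastically smaller.
\end{itemize}
For $H=V$, the set $T^{\{0\}}$ converges in law as $V\uparrow\Z^d$ to a finite tree $\fT$. By \cite[Section 7]{Hut},
\begin{equation}\label{e:arm}
\bP(\fT\not\subset B_r)\le Cr^{-2}.
\end{equation}
Let $\gamma$ be LERW from $x$ to the complement of a set containing $Q(x,4N)$. By \cite[Proposition 3.11]{BJ},
\begin{equation}\label{e:len}
\bP(\gamma\text{ leaves }Q(x,N)\text{ within }\lambda N^2\text{ steps})\le Ce^{-c/\lambda}.
\end{equation}
By the comparison in the proof of \cite[Theorem 3.12]{BJ}, this also holds for the path from $x$ to $0$ in $\fT$, conditionally on $x\in\fT$, when $N\le\|x\|/8$.

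\medskip\noindent{\bf Notation for sandpiles.}
The facts in this paragraph can be found in \cite{Jar,JR,BHJ}. We describe a stable configuration $\xi$ on a finite graph by its \emph{thresholds} $\theta(v)=\deg(v)-\xi(v)\ge1$. The set \emph{burnt from} $Z$ is obtained by starting with $Z$ and repeatedly adding any non-sink vertex $v$ having $\theta(v)$ edges to the current set. A configuration is recurrent if everything burns from the sink. There are as many recurrent configurations as spanning trees, and adding a grain and stabilizing permutes them. Dhar's formula says that, for a uniform recurrent configuration, the mean toppling numbers are given by the inverse Laplacian applied to the added grains.

Let $\sR_Z$ be the set of recurrent configurations on $V\setminus Z$, with sink $Z\cup V^c$, and let $\nu_V$ be uniform on $\sR_\emptyset$. For $\xi\in\sR_Z$ let $W(\xi)$ be the set burnt from $Z$ alone. If we add $\deg_Z(v)$ grains at each $v$ and stabilize, then the sites of $W(\xi)\setminus Z$ topple once and no others topple. Call the result $\Phi\xi$. The map $\Phi$ permutes $\sR_Z$.

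An avalanche can be performed by repeatedly toppling $0$ once and stabilizing elsewhere. This produces the \emph{waves} $W_1,\dots,W_{n(0)}$, and $n=\sum_i1_{W_i}$. If $\xi_i$ is the configuration off $0$ before the $i$th wave, then $W_i=W(\xi_i)$ with $Z=\{0\}$. Each element of $\sR_{\{0\}}$ arises in this way exactly once. Hence, for $\xi$ uniform on $\sR_{\{0\}}$,
\begin{equation}\label{e:waveV}
\bE_{\nu_V}\sum_if(\xi_i)=g_{V,\emptyset}(0,0)\,\bE f(\xi).
\end{equation}
As avalanches are $\nu$-a.s.\ finite, the law of the sequence of waves under $\nu_V$ converges in total variation to its law under $\nu$.

\medskip\noindent{\bf A note on constants.}
Unless we indicate otherwise, $c$ and $C$ depend only on $d$, and may differ at each appearance. The box $V$ is taken large after all other parameters have been fixed.

\section{Properties of the LERW and the forest}

The main result of this section is Proposition \ref{P:pass}, which shows that a long branch contains many copies of a certain pattern. We begin by defining the pattern and the scales.

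Let $\Lam$ be a large integer, and set
\begin{equation}\label{e:par}
M=\lceil\log\Lam\,(\log\log\Lam)^2\rceil,\quad R=R(\Lam)=\lceil e^{M(\log M)^2}\rceil,\quad N=\lfloor R/10\rfloor,\quad\ell=\Lam^5.
\end{equation}
For any fixed $c,C>0$ we then have, as $\Lam\to\infty$,
\[
e^{C\sqrt M}\ll\Lam,\qquad\Lam^C\ll e^{cM/\log M},\qquad e^{CM\log M}\ll R\ll e^{c\Lam}.
\]

For $z\in\Z^d$ let the \emph{ring} $O_z$ be the boundary of the rectangle $z+[0,2]e_1+[0,M]e_2$. It is an induced cycle of length $2M+4$. Put $z'=z+e_1$. The \emph{wire} is the path $U_z=O_z\setminus\{z,z'\}$, and its \emph{side} is $A_z=\partial U_z\setminus\{z,z'\}$. We say that $z$ is \emph{bare} in a forest if no edge between $U_z$ and $A_z$ is present.

Let $z_1,\dots,z_k$ be distinct points in one residue class modulo $\ell\Z^d$, with $k\le\Lam^2$. Then
\begin{equation}\label{e:beta}
\Big|\bigcup_iA_{z_i}\Big|\ge kM,\qquad\beta\Big(\bigcup_iA_{z_i}\Big)\le C\log M+CkM/\ell\le C\log M.
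\end{equation}
Any part of a lattice path inside a wire can be shifted by $e_3$. So $\Z^d\setminus\bigcup_iU_{z_i}$ is roughly isometric to $\Z^d$, with constants depending only on $d$. By the stability of Gaussian heat kernel bounds \cite{Del,Bar}, simple random walk on this graph has Green function at most $CG$. We call the sets $H=V\setminus\bigcup_iU_{z_i}$, including $H=V$, \emph{admissible}.

\begin{lemma}\label{L:exp}
Consider the uniform forest on an admissible $H$, rooted at $Z$. For finite $A$ and $0\le t\le c/\beta(A)$,
\[
\bE e^{t|T^Z\cap A|}\le\exp\Big(Ct\sum_{z\in Z}\phi_A(z)\Big).
\]
\end{lemma}

\begin{proof}
A \emph{shape} with $i$ leaves is a tree with a root of degree one, $i$ labelled leaves, and $i-1$ vertices of degree three. There are $(2i-3)!!\le2^ii!$ of them. If $y_1,\dots,y_j\in T^Z$, partition the indices according to the roots of the $y$'s. The subtree spanned by a block and its root is an edge-disjoint union of paths, possibly trivial, indexed by the edges of a shape. Fix the shapes and the positions of their vertices, and run Wilson's algorithm from these positions, parents before children. Each walk must hit the position of its parent. So the probability is at most a product of factors $CG$, one for each edge.

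By \eqref{e:3G} we have $G(\phi_A^2)\le C\beta(A)\phi_A$. Summing over positions from the leaves inwards, a shape with $i$ leaves in $A$ and root $z$ therefore contributes at most $C^i\beta(A)^{i-1}\phi_A(z)$. Summing over partitions by the exponential formula, we get
\[
\log\bE e^{t|T^Z\cap A|}\le\sum_{z\in Z}\phi_A(z)\sum_{i\ge1}(Ct)^i\beta(A)^{i-1}.\qedhere
\]
\end{proof}

In the rest of this section, and in the next, we assume that
\begin{equation}\label{e:setup}
Z=Q_\rho,\qquad\rho^{d+1}\le\Lam,\qquad\|x\|=R.
\end{equation}
We consider the uniform forest on $V$ rooted at $Z$, and write $\gamma$ for the path from $x$ to $Z\cup V^c$.

Let $a$ be the probability that $0$ is bare in the uniform spanning forest of $\Z^d$. Delete the at most $CM$ edges concerned one at a time. Each lies on a cycle of length at most $CM$ in the remaining graph, and so is absent with conditional probability at least $c/M$. Hence $a\ge e^{-CM\log M}=R^{-o(1)}$. Moreover,
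\begin{equation}\label{e:bare}
a/2\le\bP(z\text{ is bare})\le2a,\qquad z\in Q(x,N).
\end{equation}
Indeed, by the transfer current theorem both probabilities are determinants of matrices of size at most $CM$ and norm at most $1$. For large $V$ their entries differ by at most $C|Z|R^{4-2d}\le R^{-3}$, so the determinants differ by at most $CM^2R^{-3}$.

Define a path by $\pi_j=je_3$ for $j\le0$, and $\pi_j=e_1+(j-1)e_3$ for $j\ge1$. Given $\delta\in(0,1)$ and an integer $b$, call $z$ \emph{good} if $\gamma$ visits $z+\pi_{-b},\dots,z+\pi_b$ consecutively, and the set $\gamma_z^*$ of its other vertices satisfies
\[
\sum_{y\in O_z\cup A_z}\phi_{\gamma_z^*}(y)^2\le\delta^2.
\]
In this case $\gamma$ steps from $z$ to $z'$, and avoids $U_z\cup A_z$.

\begin{lemma}\label{L:good}
For each $\delta$ there are $b$ and $c>0$, depending only on $\delta$ and $d$, such that for large $\Lam$ the box $Q(x,N)$ contains at least $cN^2/\Lam$ good points with probability at least $1-e^{-c\Lam}$.
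\end{lemma}

\begin{proof}
Construct $\gamma$ from a walk $S$ started at $x$, which we let run forever. Put $D=\Lam^2$ and $w=\Lam^{10d}$. We describe three events, each of probability at least $1-e^{-c\Lam}$, and then count good points.

\smallskip\emph{Occupation.}
By \eqref{e:kh} and a union bound, we may assume that $S$ spends at most $\Lam N^2$ steps in $Q(x,3N)$, and that
\begin{equation}\label{e:occ}
\sum_s(u+\|S_s-y\|)^{2-d}\le\Lam/u,\qquad y\in Q(x,2N),\quad u\in\{D,\sqrt w\}.
\end{equation}

\smallskip\emph{Returns.}
Call the block of times $(jw,(j+1)w]$ \emph{bad} if $S_{(j-1)w}\in Q(x,2N)$ and during the block $S$ comes within distance $D$ of $S[0,(j-1)w]$. Given the walk up to time $(j-1)w$, this has probability at most
\[
CD^d\sum_{s\le(j-1)w}\big(\sqrt w+\|S_s-S_{(j-1)w}\|\big)^{2-d}.
\]
This is at most $C\Lam^{1-3d}$ unless \eqref{e:occ} has already failed. On the occupation event, at most $\Lam N^2/w$ values of $j$ have $S_{(j-1)w}\in Q(x,2N)$. Treating even and odd $j$ separately and comparing with a binomial variable, we may assume that there are at most $C\Lam^{2-3d}N^2/w$ bad blocks.

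\smallskip\emph{Local patterns.}
Call a time $t$ \emph{nice} if, with $z=S_t$:
\begin{itemize}
\item[(i)] $S_{t+j}=z+\pi_j$ for $|j|\le b$;
\item[(ii)] $S[t-3w,t-b)$, $S[t-b,t+b]$ and $S(t+b,t+3w]$ are disjoint;
\item[(iii)] $\sum_{y\in O_z\cup A_z}\big(\sum_{b<|s-t|\le3w}G(y,S_s)\big)^2\le\delta^2/4$.
\end{itemize}
Given (i), the outer pieces, seen from $z$, are independent walks from $\pi_{\pm b}$. They both avoid the middle piece with probability bounded below uniformly in $b$, and they meet with probability at most $C/b$. For either walk and $y\in O_0\cup A_0$, the second moment of $\sum_sG(y,S_s)$ is at most
\[
C\sum_vG(\pi_{\pm b},v)\br{v-y}^{6-2d}\le C(b+\|y\|)^{-2}.
\]
The sum of these bounds over $y$ is at most $C/b$. So we can fix $b$ such that $t$ is nice with probability at least $c$.

Let $J_i=(i\Lam w,(i+1)\Lam w]$. Niceness depends only on the increments within time $3w$. By Hoeffding's inequality for finitely dependent variables, $J_i$ has at least $c\Lam w$ nice times with probability at least $1-e^{-c\Lam}$, independently of $S_{(i-1)\Lam w}$. The expected number of $i$ with $S_{(i-1)\Lam w}\in Q(x,2N)$ is at most $CN^2$. So we may assume that the bound holds for all such $i$.

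\smallskip\emph{Counting.}
For $v\in\gamma$, let $\sigma(v)$ be the last visit of $S$ to $v$ before it hits $Z\cup V^c$. The part of $\gamma$ up to $v$ is $\sL S[0,\sigma(v)]$. By \eqref{e:len} we may assume that $\gamma$ has at least $cN^2/\Lam$ vertices in $Q(x,N/2)$. Their times $\sigma(v)$ occupy at least $cN^2/(\Lam^2w)$ intervals $J_i$. Keep those with $i\ge4$ for which $J_{i-3}\cup\dots\cup J_i$ contains no bad block. At least half are kept. For each time $s$ in such a union, $S_s$ lies in $Q(x,N)$ and is at distance more than $D$ from $S[0,s-2w]$.

Let $J_i$ be kept, $\sigma(v)\in J_i$, and let $t\in J_{i-2}$ be nice. By (ii) and the last observation, $S[0,t-b)$, $S[t-b,t+b]$ and $S(t+b,\sigma(v)]$ are disjoint. So the middle piece survives in $\gamma$. This gives at least $cN^2/\Lam$ distinct points $z=S_t$. Discard those within distance $D$ of a site visited during a bad block; there are at most $C\Lam^{2-d}N^2$ of them. For each remaining point, $\|S_s-z\|>D$ whenever $|s-t|>3w$. By \eqref{e:occ}, these times contribute at most $C/\Lam$ to $\phi_{\gamma_z^*}(y)$ for $y\in O_z\cup A_z$. Since $\sqrt M/\Lam\to0$, condition (iii) shows that $z$ is good.
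\end{proof}

When $x\in T^Z$, call $z\in Q(x,N)$ a \emph{passage} if $\gamma$ goes from $z$ to $z'$ along the wire $U_z$, and $A_z\cap T^Z=\emptyset$. Put
\[
K=aN^2\Lam^{-6d}.
\]

\begin{proposition}\label{P:pass}
For large $\Lam$,
\[
\bP(x\in T^Z\text{ and there are fewer than $K$ passages})\le e^{-c\Lam}.
\]
\end{proposition}

\begin{proof}
Condition on a path $\gamma$ that ends in $Z$ and satisfies the conclusion of Lemma \ref{L:good}, with $\delta=\delta(d)$ chosen below. Some residue class modulo $\ell\Z^d$ contains a set $\mathcal G$ of at least $cN^2/(\Lam\ell^d)$ good points of $Q(x,N)$. By (F2) and \eqref{e:bare}, the events that these points are bare are conditionally negatively associated, and each has conditional probability at least $a/2$. Let $\mu\ge caN^2/(\Lam\ell^d)\ge N$ be the sum of these probabilities. Call $z\in\mathcal G$ \emph{isolated} if it is bare and $A_z\cap T^Z=\emptyset$.

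\medskip\emph{Claim.} Let $k=\Lam^2$, and let $z_1,\dots,z_k\in\mathcal G$ be distinct. Given $\gamma$ and that they are all bare, the probability that none is isolated is at most $2e^{-\Lam/2}$.

\smallskip\emph{Proof of Claim.}
Off the $k$ wires we have a uniform forest on an admissible set, rooted at $Z\cup\gamma$. Run Wilson's algorithm in $k$ stages. Stage $i$ uses independent walks $X^y$, $y\in A_{z_i}$, whose paths we reveal until they leave $V$. If all these walks avoid $Z$, $\gamma$ and the walks of earlier stages, then $z_i$ is isolated. Let
\[
Y_i=\sum_{j<i}\sum_{y\in A_{z_j}}\sum_s\phi_{A_{z_i}}(X^y_s).
\]
The walk $X^y$ of stage $i$ hits $z_i+\pi[-b,b]$ with probability at most $\min(1-c_0,C\br{y-z_i}^{3-d})$. Here $c_0=c_0(d)>0$, as is seen by first moving a bounded distance in one of the directions $\pm e_4$. If $Y_i\le\delta$, the conditional probability that it hits $\gamma^*_{z_i}$, $Z$ or an earlier stage is at most $C\delta$. By Cauchy--Schwarz, the sum of these last probabilities over $y\in A_{z_i}$ is at most $C\sqrt M$. Fix $\delta$ with $C\delta\le c_0/2$. On $\{Y_i\le\delta\}$, stage $i$ then succeeds with conditional probability at least $e^{-C\sqrt M}\ge1/\Lam$.

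Let $f_j=\sum_{i\ne j}\phi_{A_{z_i}}$. Then $\|Gf_j\|_\infty\le C\log M$, and $Gf_j\le CkM/\ell$ on $A_{z_j}$. By \eqref{e:kh},
\[
\bE\exp\Big(\frac c{\log M}\sum_iY_i\Big)\le(1+CkM/\ell)^{CkM}\le2.
\]
So, except with probability $2e^{-ck/\log M}$, at least $k/2$ stages have $Y_i\le\delta$. The probability that there are this many and all fail is at most $(1-1/\Lam)^{k/2}$. This proves the Claim.

\medskip
Let $B$ count the bare points of $\mathcal G$, and $B'$ those that are bare but not isolated. Put $\eps=1/(16\Lam)$. By negative association, $\bP(B<(1-\eps)\mu\mid\gamma)\le e^{-\eps^2\mu/2}$. By negative association and the Claim, the $k$th factorial moment of $B'$ is at most $2e^{-\Lam/2}\mu^k$. As $k\le\eps\mu$,
\[
\bP(B'\ge(1-2\eps)\mu\mid\gamma)\le2e^{-\Lam/2}(1-3\eps)^{-k}\le2e^{-\Lam/4}.
\]
Thus there are at least $\eps\mu$ isolated points, except with probability $e^{-c\Lam}$.

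It remains to send $\gamma$ around some of these rings. We now drop the conditioning on $\gamma$ and fix a residue class. Let $\mathcal Z$ be the set of $z\in Q(x,N)$ in this class such that $O_z\subset T^Z$, $A_z\cap T^Z=\emptyset$, and $\gamma$ goes from $z$ to $z'$ either directly or along the wire. Every isolated point of the class is in $\mathcal Z$. For $z\in\mathcal Z$, exactly one edge of $O_z$ is missing from the forest. Moving the missing edge around the ring gives another forest with the same $T^Z$ and $\mathcal Z$. So, given the forest up to such moves, the missing edges are independent and uniform. The point $z$ is a passage when $\{z,z'\}$ is missing, which has probability $1/(2M+4)$. A binomial tail bound and a union bound over the $\ell^d$ classes now give at least $caN^2/(\Lam^2\ell^dM)\ge K$ passages, except with probability $e^{-c\Lam}$.
\end{proof}

\section{Upper bound on the overlap of successive waves}

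In this section we prove the following estimate.

\begin{proposition}\label{P:overlap}
Assume \eqref{e:par} and \eqref{e:setup}, with $\Lam$ large, and let $\xi$ be uniform on $\sR_Z$. Then
\[
\bP\big(x\in W(\xi)\cap W(\Phi\xi)\big)\le e^{-c\Lam}.
\]
\end{proposition}

We first describe the configuration that a wave leaves behind; compare \cite{JW,BR}. The lemma holds for any nonempty $Z\subset V$.

\begin{lemma}\label{L:after}
Let $\xi$ be uniform on $\sR_Z$. Then $F=W(\xi)$ has the law of $T^Z$. The thresholds of $\Phi\xi$ are
\[
\theta'=\theta_{\rm in}+2d-\deg_F\ \text{ on }F\setminus Z,\qquad\theta'=\theta_{\rm out}\ \text{ on }V\setminus F.
\]
Here, given $F$, $\theta_{\rm in}$ is uniform recurrent on the graph induced by $F$ with sink $Z$, and $\theta_{\rm out}$ is uniform recurrent on the graph induced by $F^c$ with sink $V^c$.
\end{lemma}

\begin{proof}
Let $\theta$ be the thresholds of a stable $\xi$. Set $\theta_{\rm in}=\theta$ on $F\setminus Z$, and $\theta_{\rm out}=\theta-\deg_F$ on $V\setminus F$. We have $\xi\in\sR_Z$ and $W(\xi)=F$ exactly when $F$ burns from $Z$ with thresholds $\theta_{\rm in}$, $\theta_{\rm out}\ge1$, and $V\setminus F$ burns from $V^c$ with thresholds $\theta_{\rm out}$. So such $\xi$ correspond to pairs of recurrent configurations, and their number equals the number of forests with $T^Z=F$. Toppling $F$ gives the formula for $\theta'$.
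\end{proof}

\subsection{Burning with a clock}

Give each directed edge a delay $\omega(u,v)\ge0$. Initially $Z$ is burnt, and $\tau=0$ on $Z$. An edge $(u,v)$ is \emph{live} if $u$ is burnt, $v$ is an unburnt non-sink vertex, and the edge has not been used. At each step we use the live edge with the least value of $\tau(u)+\omega(u,v)$, breaking ties by a fixed order. If it is the $\theta(v)$th edge into $v$ to be used, then $v$ burns, $u$ becomes its \emph{parent}, and $\tau(v)=\tau(u)+\omega(u,v)$. The values at which edges are used are nondecreasing.

When no live edge remains, we have found the set burnt from $Z$. If $V^c$ is part of the graph, we then declare it burnt and continue, using live edges in the fixed order. For a recurrent configuration the parent edges form a spanning forest.

We allow $\omega$ to depend on the configuration, and call it \emph{adapted} if the delay of each live edge is determined by the thresholds of the sites burnt so far. In that case the procedure can be replayed from the forest alone: a site burns when its parent edge is used, and at that moment we learn its threshold. So the map from recurrent configurations to forests is injective, and hence bijective. If the threshold of a site is known in advance, its parent edge is not needed for the replay.

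For $\xi'\in\sR_Z$ with thresholds $\theta'$, call $z\in Q(x,N)$ a \emph{gate} if $\theta'=2d-1$ on $U_z$. Put $\omega(z+e_2,z)=1$ for each gate $z$, and let all other delays be $0$.

These delays are adapted. To see this, write the ring as $u_0=z',u_1,\dots,u_m=z+e_2,u_{m+1}=z$, and suppose that $(u_m,z)$ is live. If $u_j$ burns before $u_{j+1}$ and has threshold $2d-1$, then all its other neighbours, including $u_{j-1}$, burnt before it. Inspecting $u_m,u_{m-1},\dots$ in turn, we either find a burnt site with another threshold, or find that the whole wire is burnt and $z$ is a gate. The same argument shows:
\begin{equation}\label{e:gate}
\parbox{0.82\textwidth}{if a gate $z\in W(\xi')$ has parent $z+e_2$, then $A_z\subset W(\xi')$, and no site outside $U_z\cup\{z\}$ has its parent in $U_z$.}
\end{equation}

\begin{lemma}\label{L:fast}
For $\xi'$ uniform on $\sR_Z$, we have $\bP(x\in W(\xi'),\ \tau(x)\ge K)\le e^{-\Lam}$.
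\end{lemma}

\begin{proof}
Let $k=\Lam$, and let $z_1,\dots,z_k\in Q(x,N)$ be distinct points of one residue class. Let $E$ be the event that $x\in W(\xi')$, the $z_i$ are gates, and the path of parent edges from $Z$ to $x$ uses their delayed edges in this order. Put $H=V\setminus\bigcup_iU_{z_i}$, $A=\bigcup_iA_{z_i}$ and $Z^+=Z\cup\{z_1,\dots,z_k\}$.

On $E$, erase the parent edges of the $z_i$ and of all sites in the $k$ wires. By \eqref{e:gate} we obtain a forest on $H$ rooted at $Z^+$. It determines $\xi'$, since the thresholds on the wires and the parents of the $z_i$ are known. Writing $y_k=x$, this forest has the following properties:
\begin{itemize}
\item[(i)] there are $y_i\in\partial U_{z_{i+1}}$, $i<k$, such that $y_i$ is joined to $z_i$ for all $i\le k$;
\item[(ii)] $A\subset T^{Z^+}$.
\end{itemize}
Every forest on $H$ rooted at $Z$ extends to a forest on $V$ in which all the $z_i$ are bare. So (F1), (F2) and \eqref{e:bare} give
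\[
\frac{\ff(H,Z^+)}{|\sR_Z|}\le C^k\frac{\ff(H,Z)}{\ff(V,Z)}\le(Ca)^k.
\]

Fix the $y_i$, in one of at most $(CM)^k$ ways. We bound the probability of (i) and (ii) for the uniform forest on $H$ rooted at $Z^+$. Start Wilson's algorithm with walks $X^i$ from the $y_i$. The roots $z_i$ are distinct, so (i) forces $X^i$ to hit $z_i$. Given these branches, apply Lemma \ref{L:exp}, adding them to the roots. By \eqref{e:beta} we may take $t=c/\log M$. The set $Z$ contributes a factor at most $2$, as $\sum_{z\in Z}\phi_A(z)\le C|Z|kMR^{2-d}$. By \eqref{e:kh}, the probability is at most
\[
2e^{-t|A|}\prod_{i=1}^k\bE\Big[e^{Ct\sum_{s\le\sigma_{z_i}}\phi_A(X^i_s)};\sigma_{z_i}<\infty\Big]
\le e^{-ckM/\log M}\prod_{i=1}^kCG(y_i,z_i).
\]
Since the points are $\ell$-separated, $G(y_i,z_i)\le CG(z_{i+1},z_i)$ for $i<k$. Summing successively over $z_1,\dots,z_k$, we obtain
\[
\sum_{z_1,\dots,z_k}\bP(E)\le\big(CaMN^2e^{-cM/\log M}\big)^k.
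\]
If $\tau(x)\ge K$, then the path uses at least $K\ell^{-d}$ delayed edges from one residue class. So at least $(K\ell^{-d}/k)^k$ of the events $E$ occur. By Markov's inequality the probability of this is at most $(CM\Lam^{11d+1}e^{-cM/\log M})^k\le e^{-\Lam}$.
\end{proof}

\subsection{Comparison of the two clocks}

\begin{proof}[Proof of Proposition \ref{P:overlap}]
Let $F=W(\xi)$, and let $\omega,\tau$ be the delays and times for $\xi'=\Phi\xi$. Given $F$, we also burn $\theta_{\rm in}$ on the graph induced by $F$. Here we give delay $\omega_{\rm in}=1$ to the edge $(z+e_2,z)$ if
\[
z\in Q(x,N),\qquad O_z\subset F,\qquad A_z\cap F=\emptyset,\qquad\theta_{\rm in}=1\text{ on }U_z,
\]
and delay $0$ to all other edges. Call the resulting times $\tau_{\rm in}$. The sites of such a wire have degree $2$ in $F$, so these delays are adapted, by the argument used for gates. By Lemma \ref{L:after}, $\theta'=2d-1$ on such a wire. Hence $\omega_{\rm in}\le\omega$.

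We claim that
\begin{equation}\label{e:mono}
\tau_{\rm in}(v)\le\tau(v),\qquad v\in F\cap W(\xi').
\end{equation}
This is clear on $Z$, and we use induction along the order in which $\xi'$ burns. When $v$ burns, it has $\theta'(v)$ previously burnt neighbours $u$ with $\tau(u)+\omega(u,v)\le\tau(v)$. At most $2d-\deg_F(v)$ of these lie outside $F$, so at least $\theta_{\rm in}(v)$ lie in $F$. By induction they satisfy $\tau_{\rm in}(u)+\omega_{\rm in}(u,v)\le\tau(v)$. If $\tau_{\rm in}(v)>\tau(v)$, all these edges would be used before the parent edge of $v$ in the burning of $F$, which is impossible. This proves \eqref{e:mono}.

By Lemma \ref{L:after} and adaptedness, $F$ together with its parent edges has the law of $T^Z$ together with its forest edges. Let $z$ be a passage of this forest. Each site of $U_z$ has two neighbours in $F$, one of which is its child, so $\theta_{\rm in}=1$ on $U_z$. Thus every passage delays the path to $x$, and $\tau_{\rm in}(x)$ is at least the number of passages. Proposition \ref{P:pass} gives
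\[
\bP(x\in F,\ \tau_{\rm in}(x)<K)\le e^{-c\Lam}.
\]
Since $\xi'$ is uniform, the result follows from \eqref{e:mono} and Lemma \ref{L:fast}.
\end{proof}

\section{Upper bound on multiple topplings}

We now pass from two successive waves to the whole avalanche.

\begin{theorem}\label{T:main}
Assume $d\ge5$. For every $A<\infty$ there is $C_A=C_A(d)$ such that
\begin{equation}\label{e:main}
\nu\big(n(x)\ge2\text{ for some }|x|\ge r\big)\le C_Ae^{-(\log r)^A},\qquad r\ge2.
\end{equation}
Consequently, for every $A<\infty$,
\begin{equation}\label{e:topple}
0\le\frac{G(x)}{2d}-\nu(x\in\Av)\le C_A\br x^{-A}.
\end{equation}
\end{theorem}

We start with a bound on the number of waves. The lattice Laplacian of $n$, without the factor $1/2d$, is at least $-2d$: inside $V$ it is the net change of height caused by the topplings, and outside $V$ it is nonnegative. So $n(S_j)+j$ is a submartingale. The exit time from a cube of radius $s$, started at its centre, has mean at most $Cs^2$, and the exit distribution is at most $Cs^{1-d}$. Averaging over $s$, we get for large $k$ that
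\begin{equation}\label{e:dense}
n(y)\ge k\quad\Longrightarrow\quad\sum_{v\in Q(y,u)}n(v)\ge c\,n(y)u^d,\qquad\text{where }u=\lfloor c\sqrt k\rfloor.
\end{equation}
Take $y=0$. There are $n(0)$ waves, so if $n(0)\ge k$ then one of them has at least $cu^d$ points in $Q_u$. We have $\beta(Q_u)\le Cu^4$. So \eqref{e:waveV} and Lemmas \ref{L:exp} and \ref{L:after} give, uniformly in $V$,
\begin{equation}\label{e:nwaves}
\nu_V(n(0)\ge k)\le Ce^{-cu^{d-4}}\le Ce^{-c\sqrt k}.
\end{equation}
In particular, we may let $V\uparrow\Z^d$ in \eqref{e:waveV} to get, for $f\ge0$,
\begin{equation}\label{e:wave}
\bE_\nu\sum_if(W_i)=\frac{G(0)}{2d}\,\bE f(\fT).
\end{equation}

Let $m(\rho)=\max_{\|y\|=\rho}n(y)$. The next lemma regroups the topplings outside $Q_\rho$ into $m(\rho)$ waves.

\begin{lemma}\label{L:dom}
Let $Z=Q_\rho$, let $\eta$ have law $\nu_V$, and put $\xi=\eta|_{V\setminus Z}$. Then $\xi\in\sR_Z$, and its law is at most $e^{C|Z|}$ times the uniform law. If $m(\rho)\le k$, then
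\[
n\le\sum_{j=0}^{k-1}1_{W(\Phi^j\xi)}\quad\text{on }V\setminus Z.
\]
In particular, $m$ is nonincreasing.
\end{lemma}

\begin{proof}
Enlarging the sink preserves recurrence. Each $\xi$ has at most $(2d)^{|Z|}$ preimages, and $|\sR_Z|\le C^{|Z|}|\sR_\emptyset|$ by (F1). If $m(\rho)\le k$, then the topplings of the avalanche outside $Z$ form a legal sequence for $\xi+k\deg_Z$. The toppling numbers of that configuration are given by the displayed sum.
\end{proof}

\begin{lemma}\label{L:step}
There is $C_1$ such that, for large $\Lam$, $\rho^{d+1}\le\Lam$ and $1\le k\le\Lam$,
\begin{align}
\nu\big(m(\rho)\le k,\ m(\Lam^{d+3})\ge C_1(k\log\Lam)^{2/3}\big)&\le e^{-\Lam},\label{e:stepa}\\
\nu\big(m(\rho)\le k,\ m(R(\Lam))>\lceil k/2\rceil\big)&\le e^{-c\Lam}.\label{e:stepb}
\end{align}
\end{lemma}

\begin{proof}
We work in a large box and use Lemma \ref{L:dom}. As $|Z|=o(\Lam)$, replacing $\xi$ by a uniform configuration costs a factor $e^{o(\Lam)}$. After this replacement, each $\Phi^j\xi$ is uniform.

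On the event in \eqref{e:stepb}, some $x$ with $\|x\|=R$ belongs to two consecutive sets $W(\Phi^j\xi)$, $j<k$. Apply Proposition \ref{P:overlap} and sum over $x$ and $j$.

For \eqref{e:stepa}, put $k'=C_1(k\log\Lam)^{2/3}$ and $u=\lfloor c\sqrt{k'}\rfloor$. We may assume $k'\le k$, since otherwise the event is empty. As $m$ is nonincreasing, on the event there are points $y_1,\dots,y_\Lam$ with $\|y_i\|=i\Lam^{d+2}$ and $n(y_i)\ge k'$. The set $A=\bigcup_iQ(y_i,u)$ has $\beta(A)\le Cu^4$. By \eqref{e:dense}, one of the $k$ sets $W(\Phi^j\xi)$ has at least $c\Lam u^{d+2}/k$ points in $A$. For fixed $j$ and $(y_i)$, Lemma \ref{L:exp} bounds the probability of this by
\[
\exp\big(C|Z|-c\Lam u^{d-2}/k\big)\le\exp\big(C|Z|-cC_1^{3/2}\Lam\log\Lam\big).
\]
There are at most $e^{C\Lam\log\Lam}$ choices of $j$ and $(y_i)$, so it suffices to take $C_1$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
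Let $t$ be a large integer and $q=\log\log t$. We construct deterministic pairs $(\rho_j,k_j)$ such that $m(\rho_j)\le k_j$ with high probability. Start with $\rho_0=k_0=t^3$, using \eqref{e:nwaves}. At each step apply Lemma \ref{L:step} with $\Lam=\rho_j^{d+1}$, never increasing $k_j$.

First use \eqref{e:stepa} $\lceil3q\rceil$ times. Each step multiplies $\log\rho_j$ by a constant, so $\log\log\rho_j\le Cq$ throughout. Also $\log k_{j+1}\le\frac23\log k_j+Cq$. At the end, therefore, $\log k_j\le Cq$.

Next use \eqref{e:stepb} until $k_j=1$. This takes at most $Cq$ steps. Since $\log R(\Lam)\le\log\Lam\,(\log\log\Lam)^5$, each step increases $\log\log\rho_j$ by at most $C\log q$, as long as $\log\log\rho_j\le q^2$. So this last bound holds to the end. Each step fails with probability at most $e^{-ct^3}$, and hence
\[
\nu\big(n(x)\ge2\text{ for some }\|x\|\ge\exp(e^{q^2})\big)\le e^{-t}.
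\]
For $t=\lceil(\log r)^A\rceil$ we have $e^{q^2}=o(\log r)$, which proves \eqref{e:main}.

By \eqref{e:wave} and Wilson's algorithm, $\bE_\nu n(x)=G(x)/2d$. The difference in \eqref{e:topple} is thus $\bE_\nu(n(x)-1)_+\le\bE_\nu[n(0);n(x)\ge2]$. Now use Cauchy--Schwarz, \eqref{e:nwaves} and \eqref{e:main}.
\end{proof}

\section{Asymptotics of avalanches}

Let $S^1,S^2,S^3$ be independent walks from $0$, and set
\begin{equation}\label{e:kappa}
\kappa=\bP\big(S^2[1,\infty)\cap\sL S^1=\emptyset,\ S^3[1,\infty)\cap(\sL S^1\cup\sL S^2)=\emptyset\big).
\end{equation}
This is positive because $d\ge5$. Let $\bN$ be the canonical measure of super-Brownian motion from $0$, with spatial generator $\Delta/2d$ and branching mechanism $\kappa\lambda^2/2$. Let $X$ be its total occupation measure, with mass $|X|$. We recall three facts from \cite{LG}. Let $\mathsf G=(-\Delta/2d)^{-1}$, whose kernel is the scaling limit of $G$. Then $\bN[X(\varphi)^k]=m_k(0)$, where
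\begin{equation}\label{e:sbm}
m_1=\mathsf G\varphi,\qquad m_k=\frac\kappa2\sum_{j=1}^{k-1}\binom kj\mathsf G(m_jm_{k-j}).
\end{equation}
Further, with $u$ the positive solution of $\Delta u=u^2$ in the unit ball with infinite boundary values,
\begin{equation}\label{e:sbm2}
\bN(|X|>s)=\sqrt{\frac2{\pi\kappa s}},\qquad\bN\big(X(\{|y|>1\})>0\big)=\frac{u(0)}{d\kappa}.
\end{equation}
In this section $\varphi\ge0$ is continuous with compact support, and constants may depend on $\varphi$. Put
\[
X_r=r^{-4}\sum_xn(x)\delta_{x/r},\qquad Y(W)=r^{-4}\sum_{x\in W}\varphi(x/r).
\]

\subsection{The scaling limit and the size}

\begin{theorem}\label{T:limit}
Assume $d\ge5$. For each $s>0$, as $r\to\infty$,
\[
r^2\,\nu(X_r\in\cdot\,,\ |X_r|>s)\longrightarrow\frac1{2d}\,\bN(X\in\cdot\,,\ |X|>s)
\]
weakly, where finite measures on $\mathbb R^d$ carry the weak topology. As $t\to\infty$,
\[
\nu(\Top>t)\sim\nu(|\Av|>t)\sim\frac1{d\sqrt{2\pi\kappa t}},
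\]
and conditionally on $\Top>t$ we have $\max_i|W_i|/\Top\to1$ in probability.
\end{theorem}

Let $\Omega_\rho$ be the event that $n(0)\le\rho$ and $n\le1$ outside $Q_\rho$. By Theorem \ref{T:main} and \eqref{e:nwaves}, $\nu(\Omega_\rho^c)$ decays faster than any power of $\rho$. On this event different waves decouple.

\begin{lemma}\label{L:two}
For all $x,y\in\Z^d$ and $\rho\ge1$,
\[
\bE_\nu\Big[\sum_{i<j}1_{\{x\in W_i,\ y\in W_j\}};\Omega_\rho\Big]\le C\rho^{2d}G(x)G(y).
\]
\end{lemma}

\begin{proof}
By Fatou's lemma it is enough to work in $V$. Let $F=W_i$ and $h=\sum_{j>i}1_{W_j}$. On $\Omega_\rho$ we have $h\le\rho$ everywhere, and $h=0$ on $F\setminus Q_\rho$. So the later topplings in $F$ send at most $2d\rho$ grains to each site of $Q_{\rho+1}\setminus F$, and none to the rest of $F^c$.

Add $2d\rho$ grains at each of these sites to the configuration $\theta_{\rm out}$ of Lemma \ref{L:after}, and stabilize on the graph with $F$ deleted. Let $h^*$ be the toppling numbers. The initial thresholds on the two graphs agree, and a toppling on the smaller graph removes no more grains. So the later topplings outside $F$ are legal there, and $h\le h^*$ off $F$ on $\Omega_\rho$.

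Now use \eqref{e:waveV}, and apply Dhar's formula given $F$. The expectation in the lemma is at most
\[
C\rho\,G(x)1_{Q_\rho}(y)+C\rho\sum_{v\in Q_{\rho+1}}\bE\big[g_{V\setminus F,\emptyset}(v,y);\ x\in F,\ v,y\notin F\big],
\]
where $F$ has the law of $T^{\{0\}}$. By (F1), the last expectation is the number of forests rooted at $\{0,v\}$ that join $x$ to $0$ and $y$ to $v$, divided by $\ff(V,\{0\})$. By (F1) and Wilson's algorithm this is at most $CG(x)G(v,y)$. Finally, $G(v,y)$ and $1_{Q_\rho}(y)$ are both at most $C\rho^{d-2}G(y)$.
\end{proof}

\begin{lemma}\label{L:mom}
For every $k\ge1$, we have $r^2\,\bE Y(\fT)^k\to\bN[X(\varphi)^k]/G(0)$.
\end{lemma}

\begin{proof}
Decompose according to the shape of the subtree spanned by $0$ and $k$ points, and the positions of its vertices, as in Lemma \ref{L:exp}. After rescaling, the sum of the products of Green functions is dominated by a convergent integral. So configurations in which two vertices are within $\eps r$, or one is outside $B_{r/\eps}$, contribute $o_\eps(1)$ to $r^2\bE Y(\fT)^k$. The remaining events are disjoint. We compute their probabilities when the rescaled positions converge to distinct points.

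For an edge $e$ of the shape, with child at $v$ and parent at $p$, let $X^e$ be a walk from $v$ conditioned to hit $p$, and stopped there. Order the edges with parents first. By Wilson's algorithm, the probability is $\prod_eG(v,p)/G(0)$ times the probability that each $X^e$ avoids the earlier loop erasures before its last step. We claim that the latter tends to $(\kappa G(0)^2)^{k-1}$.

The expected number of visits of $X^e$ to $y$ is at most $C[G(v,y)+G(y,p)]$. So the probability that two walks meet, other than within distance $D$ of a common endpoint, is $O(D^{4-d})+o(1)$. For fixed $j$, the first $j$ steps of $X^e$ and its reversed last $j$ steps converge to those of two independent walks, the second conditioned never to return. This follows from the Markov property and the asymptotics of $G$. The rest of $X^e$ visits a fixed neighbourhood of an endpoint with a probability that tends to $0$ as $r\to\infty$ and then $j\to\infty$. The limiting walks have infinitely many cut times, since $d\ge5$. Hence the parts of $X^e$ and $\sL X^e$ within distance $D$ of the endpoints converge jointly, and the limits at different branch points are independent.

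At a branch point we see one outgoing LERW and two incoming walks. Seen from that point, the incoming walks are erased in reverse order. By \cite[Lemma 7.2.1]{Law}, reversing the order of erasure does not change the joint law of the erased path and the edges traversed. Each conditioning not to return has probability $1/G(0)$. So each of the $k-1$ branch points contributes $\kappa G(0)^2$, as claimed.

There are $2k-1$ edges, so the probability is asymptotic to $G(0)^{-1}\kappa^{k-1}\prod_eG(v,p)$. Summing over positions and shapes gives \eqref{e:sbm}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:limit}]
Fix $k$, and let $Y_i=Y(W_i)$ and $\rho=r^\eps$, with $\eps=1/(2d+2k)$. By \eqref{e:wave} and Lemma \ref{L:exp}, the complement of $\Omega'=\Omega_\rho\cap\{\max_iY_i\le\rho\}$ has probability smaller than any power of $r$. Since $X_r(\varphi)\le Cr^dn(0)$, its contribution to the $k$th moment is negligible. On $\Omega'$,
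\[
0\le X_r(\varphi)^k-\sum_iY_i^k\le k^2\rho^{2k}\sum_{i<j}Y_iY_j,
\]
while Lemma \ref{L:two} gives
\begin{equation}\label{e:cross}
\bE_\nu\Big[\sum_{i<j}Y_iY_j;\Omega_\rho\Big]\le C\rho^{2d}r^{-4}.
\end{equation}
So, by \eqref{e:wave} and Lemma \ref{L:mom},
\[
r^2\,\bE_\nu X_r(\varphi)^k\to(2d)^{-1}\bN[X(\varphi)^k].
\]
Mixed moments converge by polarization, and the limits are at most $C^kk!$.

Let $\chi:\mathbb R^d\to[0,1]$ be continuous, compactly supported, and equal to $1$ on $\{|y|\le L\}$. By the method of moments, the finite measures $r^2\bE_\nu[X_r(\chi);\chi X_r\in\cdot\,]$ converge weakly to $(2d)^{-1}\bN[X(\chi);\chi X\in\cdot\,]$. Dividing by the mass, we get
\[
r^2\,\bE_\nu f(\chi X_r)\to(2d)^{-1}\bN[f(\chi X)]
\]
for bounded continuous $f$ that vanish on measures of small mass. By \eqref{e:arm} and \eqref{e:wave}, $r^2\nu(\Rad>Lr)\le CL^{-2}$, so we can remove $\chi$ by letting $L\to\infty$. As $\bN(|X|=s)=0$, the first assertion follows.

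Taking $t=r^4$ and using \eqref{e:sbm2} gives the tail of $\Top$. On $\Omega_\rho$ we have $0\le\Top-|\Av|\le C\rho^{d+1}=o(t)$, so $|\Av|$ has the same tail. Finally,
\[
\Top\,\big(\Top-\max_i|W_i|\big)\le2\sum_{i<j}|W_i||W_j|.
\]
The last assertion follows from \eqref{e:cross} with $\varphi=\chi$, Markov's inequality, and the bound on $\Rad$.
\end{proof}

\subsection{The radius}

\begin{theorem}\label{T:rad}
Assume $d\ge5$. Then $r^2\nu(\Rad>r)\to u(0)/(2d^2\kappa)$ as $r\to\infty$.
\end{theorem}

\begin{proof}
The lower bound follows from Theorem \ref{T:limit} and \eqref{e:sbm2}. For the upper bound, fix $\eps\in(0,1)$, on which constants may now depend. Let $\varphi$ be supported in $\{|y|>1\}$ and equal to $1$ on $\{1+\eps\le|y|\le1+3\eps\}$, and write $Y=Y(\fT)$. We will show that
\begin{equation}\label{e:thin}
\lim_{\alpha\downarrow0}\limsup_{r\to\infty}r^2\,\bP\big(\fT\not\subset B_{(1+4\eps)r},\ Y\le\alpha\big)=0.
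\end{equation}
By \eqref{e:wave} and Theorem \ref{T:limit}, this gives $\limsup r^2\nu(\Rad>(1+4\eps)r)\le(2d)^{-1}\bN(X(\varphi)>0)$. The theorem then follows from \eqref{e:sbm2} on letting $\eps\downarrow0$.

Let $\mathcal A=\{v:(1+\eps)r\le|v|\le(1+3\eps)r\}$. Call $v\in\fT\cap\mathcal A$ \emph{deep} if it has a descendant at distance at least $\eps r$. Condition on the path from $v$ to $0$, and on the branches from any given sites, provided these are not joined to $0$. By (F2), the descendants of $v$ are then stochastically dominated by $v+\fT$. So, by \eqref{e:arm}, $v$ is deep with conditional probability at most $Cr^{-2}$.

If $\fT\not\subset B_{(1+4\eps)r}$, then a path of deep vertices, directed away from the root, crosses $\mathcal A$ outwards. Let $t_j$ be the first time that it reaches radius $(1+3\eps-\eps2^{-j})r$, and put $L_j=t_{j+1}-t_j$. Fix $\lambda\in(0,1)$ and let $\lambda_j=\lambda8^{-j}$. There are two cases.

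\smallskip\emph{Case 1: $L_0\le\lambda r^2$.}
We have $L_j\ge\eps2^{-j-1}r-1$, which exceeds $\lambda_jr^2$ when $2^j$ is a large constant times $\sqrt r$. So there is a $j$ with $2^j\le C\sqrt r$, $L_j\le\lambda_jr^2$ and $L_{j+1}>\lambda_{j+1}r^2$. Let $v$ be one of the first $\lceil\lambda_{j+1}r^2\rceil$ vertices from time $t_{j+1}$ on. Then $v$ is deep, and its path to $0$ leaves $Q(v,c2^{-j}r)$ within $2\lambda_jr^2$ steps. As $\sum_{v\in\mathcal A}G(v)\le Cr^2$, Markov's inequality and \eqref{e:len} bound the probability of this case by
\[
Cr^{-2}\sum_{j\ge0}\lambda_{j+1}^{-1}e^{-c2^j/\lambda}.
\]
The sum tends to $0$ with $\lambda$.

\smallskip\emph{Case 2: $L_0>\lambda r^2$.}
Now there are at least $\lambda r^2$ deep vertices. Mark each site $y$ independently with probability $1-\exp(-\varphi(y/r)/(\alpha r^4))$. Given $\fT$, the probability that it has no marked site is $e^{-Y/\alpha}$, which is at least $e^{-1}$ if $Y\le\alpha$. Revealing the path from $v$ and the branches from the marked sites, we bound the probability that this case occurs and $Y\le\alpha$ by
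\[
\frac e{\lambda r^2}\sum_{v\in\mathcal A}Cr^{-2}\,\bP(v\in\fT,\ \fT\text{ has no marked site})\le\frac C\lambda\,\bE\big[Ye^{-Y/\alpha}\big].
\]
By Lemma \ref{L:mom} and the method of moments,
\[
r^2\,\bE\big[Ye^{-Y/\alpha}\big]\to G(0)^{-1}\bN\big[X(\varphi)e^{-X(\varphi)/\alpha}\big],
\]
which tends to $0$ with $\alpha$. Letting $\alpha\downarrow0$ and then $\lambda\downarrow0$ proves \eqref{e:thin}.
\end{proof}

\begin{remark}
The argument does not cover $d\le4$. There the estimate \eqref{e:beta} has no analogue, since a large tree typically contains all the sites near a typical point of one of its branches. The logarithmic corrections for $d=4$ and the avalanche exponents for $d=3$ remain open; see \cite{HS,LLS}.
\end{remark}

\end{document}
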